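\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Sh}{\mathfrak{S}_p}
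\newcommand{\bL}{\overline{\Lambda}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Symp}{\mathrm{Sp}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\RZ}{\mathrm{RZ}}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ini}{in}

\title[Derived Hecke operators on Siegel theta series]
{A Harris--Venkatesh reciprocity law for derived Hecke operators:
Siegel theta series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harris and Venkatesh predict that the derived Hecke operators at all
primes $p$ act on a weight-one form through the reductions of a single
unit. We prove the corresponding reciprocity law for cuspidal theta
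series of weight $r$ on Siegel modular varieties of every genus
$r\geq2$ and every level. A higher Chow cycle on an orthogonal Shimura
variety replaces the unit, and restriction to the supersingular locus
replaces reduction modulo $p$. The cycle comes from a syzygy among
Borcherds products. The proof rests on a formula for the values of
Borcherds products at superspecial points in terms of the Shimura class.
\end{abstract}

\maketitle

\part*{Introduction}

The Hecke eigenvalues of a weight-one newform $f$ of level $N$ occur in
both $H^0$ and $H^1$ of the Hodge bundle on the modular curve. Following
the general conjectures of Venkatesh~\cite{Ven},
Harris--Venkatesh~\cite{HV} attach to an auxiliary prime $p$ a derived
Hecke operator $T_{p,N}$, which passes from $H^0$ to $H^1$ modulo $p-1$.
They predict that these operators have a common source in characteristic
zero.

Throughout, $p$ and $\ell$ are primes not dividing $6N$, with
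$\ell^t\Vert p-1$ and $t\geq1$, and
$\log_\ell:\F_p^\times\to\Z/\ell^t\Z$ is a surjective homomorphism.

\begin{conjecture}[Harris--Venkatesh]\label{conj:hv}
There are an integer $m\geq1$ and an element $u$ of the unit group of the
adjoint representation of $f$ such that, for all $p$ and $\ell$,
\[
 m\,\langle T_{p,N}f,f^*\rangle=\log_\ell\Reg_p(u).
\]
Here $f^*$ is the dual newform and $\Reg_p$ is a reduction map modulo $p$.
\end{conjecture}

Darmon--Harris--Rotger--Venkatesh~\cite{DHRV} proved this for dihedral
forms with restricted ramification, and Lecouturier~\cite{Lec} obtained
further cases up to sign. The imaginary dihedral case is known in full.

\begin{theorem}[R.~Zhang~\cite{RZ}]\label{thm:zhang}
Conjecture~\ref{conj:hv} holds for all imaginary dihedral forms.
\end{theorem}

Imaginary dihedral forms are the cuspidal theta series of genus $1$
attached to positive definite lattices of rank $2$. They begin an
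infinite series. A cuspidal eigenform made from the genus-$r$ theta series
of lattices of rank $2r$ has weight $r$, which is a limit of discrete
series. Its adjoint representation has the form
$\wedge^2\sigma\oplus\sigma$, with $\sigma$ orthogonal of dimension $2r$.
When $\det\sigma\neq1$, the passage from $H^0$ to $H^1$ should be
governed by the motivic cohomology of $\sigma(1)$. For $r\geq2$ this is
no longer a group of units, because $\sigma$ is not an Artin motive.

Archimedean conjectures in such settings were formulated by Oh~\cite{Oh}
and Horawa--Prasanna~\cite{HoP}. The latter prove an archimedean result
in genus $2$, for lifts of Hilbert modular forms, using the higher Chow
cycles of Ramakrishnan~\cite{Ram}. We know of no earlier result modulo
$p$ in coherent cohomology that involves a motive other than an Artin
motive. This article proves one in every genus.

Fix $r\geq2$ and an even lattice $(L,Q)$ of signature $(2r-2,2)$. Let
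$\chi$ be the quadratic character attached to $(-1)^r\det L$, and choose
$N\geq3$ with $NQ(L^\vee)\subset\Z$. Let $Y/\Q$ be the Shimura variety of
$\SO(L_\Q)$ at a neat level $K$ that preserves $L$, acts trivially on
$L^\vee/L$, and equals $\SO(L_v)$ at all $v\nmid N$. Let $X$ be a smooth
toroidal compactification of the Siegel variety of genus $r$ and full
level $N$ over $A:=\Z[1/(6N),\zeta_N]$, with Hodge line bundle $\omega$.
The character
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)
\mapsto\log_\ell\det a$ of $\Gamma_0(p)$ defines a Shimura class $\Sh$.
As in genus one, the derived Hecke operator is
\[
 T_{p,N}:H^0(X,\omega^r)\longrightarrow H^1(X_{A/\ell^t},\omega^r),
 \qquad f\longmapsto\Tr^{Np}_N\bigl(\Sh\cup f(p\tau)\bigr).
\]

Suppose that $\chi(p)=-1$. The supersingular locus of $Y_{\F_p}$ then has
dimension $r-1$. Let $S$ be the normalization of one of its geometric
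components; it is smooth and projective over $\F:=\F_{p^2}$. It
determines two objects. The first is a regulator on the higher Chow group
$\CH^r(Y,1)=H^{2r-1}_{\mathrm{mot}}(Y,\Z(r))$, given by specialization,
restriction and push-forward:
\[
 \Reg_S:\CH^r(Y,1)\longrightarrow\CH^r(S,1)\longrightarrow
 \F^\times\xrightarrow{\ \Nm\ }\F_p^\times .
\]
The second is the positive definite lattice $\Lambda_S$ of special
endomorphisms along $S$. It has rank $2r$ and is identified with $L$ away
from $p$, up to $K$. The rescaled lattice $M_S:=(\Lambda_S,Q/p)$ is even
and has level dividing $N$. For each
$\mu\in(L^\vee/L)^r=(M_S^\vee/M_S)^r$, it has a theta series
$\theta_{S,\mu}\in H^0(X,\omega^r)$.

We extend $\Reg_S$ and $\theta_{S,\mu}$ linearly to cycles
$C=\sum n_SS$. We call $C$ \emph{cuspidal} if its theta lifts to genus
$r-1$ vanish; see Definition~\ref{def:cusp}. By Rallis~\cite{Ral}, this is
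the usual condition for the lift to genus $r$ to be cuspidal. Our main
result is the following.

\begin{theorem}\label{thm:main}
Let $r\geq2$.
\begin{enumerate}[(a)]
\item For each $\mu$ there are an integer $m\geq1$ and an element
\[
 u\in H^1(X,\omega^r)\otimes_\Z\CH^r(Y,1)
\]
such that, for every $p$ with $\chi(p)=-1$, every $\ell$, and every
cuspidal supersingular cycle $C$ modulo $p$,
\[
 m\,T_{p,N}(\theta_{C,\mu})=(1\otimes\log_\ell\Reg_C)(u)
 \qquad\text{in }H^1(X_{A/\ell^t},\omega^r).
\]
\item If $\chi(p)=1$, then $r!\,T_{p,N}$ kills the genus-$r$ theta series
of all positive definite even lattices of rank $2r$, character $\chi$, and
level dividing $N$.
\end{enumerate}
\end{theorem}

The class $u$ and the integer $m$ are independent of $p$, $\ell$ and $C$.
There is no hypothesis on ramification or on Galois images, and $p$ need
not be a Taylor--Wiles prime. Part (b) is the analogue of the vanishing at
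split primes in \cite[Section~1.3]{DHRV}.

\begin{remark}
Every positive definite even lattice $M$ of rank $2r$ with $\chi_M(p)=-1$
occurs as some $M_S$, for a lattice $L$ whose genus depends only on $M$
and on $p$ modulo the level of $M$. A theta lift from an orthogonal
similitude group is a collection of forms indexed by the components
$a\in(\Z/N\Z)^\times$ of the Siegel variety. On the identity component,
$T_{p,N}$ involves only the member indexed by $p$. Thus
Theorem~\ref{thm:main} describes all the $T_{p,N}$ on a fixed cuspidal
lift by one class $u$.

For $r=2$, the examples include the weight-two Siegel forms of the abelian
surfaces $\mathrm{Res}_{k/\Q}E$, where $E$ is an elliptic curve over a
real quadratic field $k$ that is not isogenous to its conjugate
\cite{FLS,JR}. Then $Y$ is a Hilbert modular surface, and the theorem is a
counterpart modulo $p$ of the result of Horawa--Prasanna.
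\end{remark}

\begin{remark}
Venkatesh's conjectures predict two further properties, which we do not
prove. The class $u$ should be integral at all primes, and its cuspidal
reductions should not all vanish. We also treat only the derived Hecke
operator of Harris--Venkatesh type. The method does not apply to exotic
weight-one forms.
\end{remark}

\section*{Ingredients of the main theorem}

The proof of Theorem~\ref{thm:zhang} pairs $T_{p,N}f$ with a holomorphic
form and compares the result with an elliptic unit. In higher genus the
Serre dual of $H^1$ does not consist of holomorphic forms, and no
distinguished class is given in advance. We use four ingredients instead:
\begin{enumerate}[\bfseries (A)]
\item a description of the dual of $H^1$ by syzygies among Borcherds
 products;
\item a formula for the pairing of $T_{p,N}(\theta_C)$ with a syzygy;
\item a formula for Borcherds products at superspecial points;
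\item the restriction to $S$ of the higher Chow cycle of a syzygy.
\end{enumerate}

\textbf{(A)}
A \emph{syzygy} is a finite family of input forms for Borcherds products
on special cycles of codimension $r-1$, whose divisors formally cancel.
Let $X^*$ be the minimal compactification and put
$\cH:=H^1(X^*,\omega^r)\otimes\Z[(L^\vee/L)^r]$. The group
$\Gamma_N:=\Symp_{2r}(\Z/N\Z)$ acts on $\cH$, through the Weil
representation on the second factor. Each syzygy $s$ defines a functional
$\langle\,\cdot\,,s\rangle$ on $\cH$, and also on the corresponding
cohomology group over any $A$-algebra.

\begin{theorem}\label{thm:dual}
The functionals $\langle\,\cdot\,,s\rangle$ span the dual of
$(\cH\otimes_A\C)^{\Gamma_N}$.
\end{theorem}

\textbf{(B)}
The class $T_{p,N}(\theta_C)$ comes from a cocycle of $\Symp_{2r}(\F_p)$
with values in a finite Weil representation. We compute this cocycle on
each simple root subgroup. As in \cite{Ven}, the Iwahori--Hecke algebra
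degenerates to a group algebra because $p\equiv1\pmod{\ell^t}$.

\textbf{(C)}
The leading term of a Borcherds product $\Psi$ at a superspecial point $z$
has a canonical norm $\Vert\Psi\Vert_z\in\F_p^\times$. Pairing the input
form of $\Psi$ with the theta series of the special endomorphisms of $z$
gives a weakly holomorphic form $h_z$ of weight $2$ for $\Gamma_0(p)$.
We extend $\Sh$ to a functional on such forms, with values in
$\Z[\zeta_p]/\ell^t$. Write $\CT$ for the constant term.

\begin{theorem}\label{thm:borcherds}
Let $F$ be an integral input form for an even lattice of signature
$(n,2)$, with $n\geq1$. After replacing $F$ by a positive multiple, there
is a Borcherds product $\Psi$ of $F$ over $\Q$ with the following
property. For all but finitely many $p$, all $\ell\geq5$ dividing $p-1$,
and all superspecial points $z$ modulo $p$,
\[
 \log_\ell\Vert\Psi\Vert_z=-\Sh(h_z)+b\,\CT(h_z)+b'.
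\]
Here $b'$ is independent of $z$, and $b$ depends only on $p$ and
$\log_\ell$.
\end{theorem}

The model for this statement is \cite[Theorem~5.4]{DHRV}, which concerns
the product $\Delta(z_1)\Delta(z_2)$. Our proof is different and uses no
Eisenstein ideal.

\textbf{(D)}
A syzygy gives a class $u_s\in\CH^r(Y,1)$. Higher cycles made of Borcherds
products on special cycles were studied by Ma~\cite{Ma}, and they extend
the construction of \cite{Ram}. Reading Fourier--Jacobi coefficients as
divisors on special cycles is an idea of W.~Zhang~\cite{WZ}. We also
recall a link between higher coherent cohomology and higher Chow groups
being proposed in lectures by L.~Xiao, though we have no written
reference. For $r\geq3$ the support of $u_s$ can meet $S$ improperly, and
we compute the restriction on the normal bundle of $S$. The outcome is an
exact formula. In it, $\xi_C$ is the natural lift of
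$(T_{p,N}\theta_{C,\mu})_\mu$ to $X^*$.

\begin{theorem}\label{thm:explicit}
Let $s$ be a syzygy. After replacing $s$ by a positive multiple, there is
a class $u_s\in\CH^r(Y,1)$ such that
\[
 \langle\xi_C,s\rangle=(-1)^r\,|\Gamma_N|\,\log_\ell\Reg_C(u_s)
\]
for all but finitely many $p$ with $\chi(p)=-1$, all $\ell$, and all
cuspidal $C$.
\end{theorem}

\section*{Outline}

Part~1 treats the Siegel variety. Sections~\ref{sec:syz}
and~\ref{sec:dual} define syzygies and prove Theorem~\ref{thm:dual}.
Section~\ref{sec:cocycles} computes the cocycle. Section~\ref{sec:hecke}
pairs it with a syzygy and proves Theorem~\ref{thm:main}(b).

Part~2 treats the orthogonal variety. Section~\ref{sec:ss} recalls the
geometry of the supersingular locus, and Section~\ref{sec:borcherds} proves
Theorem~\ref{thm:borcherds}. Section~\ref{sec:cycles} constructs and
restricts $u_s$. Section~\ref{sec:end} proves Theorems~\ref{thm:explicit}
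and~\ref{thm:main}(a).

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\part{Derived Hecke operators and syzygies}

\section{Syzygies}\label{sec:syz}

\subsection{Fourier--Jacobi expansions}
Our vector-valued forms have one component for each
$\mu\in(L^\vee/L)^r$. The group $\Symp_{2r}(\Z)$ acts on them on the left,
by the slash action twisted by the Weil representation of $L$. That
representation is defined over $A$ and factors through $\Gamma_N$. Put
$n_0:=|\Gamma_N|$ and $\Tr:=\sum_{\gamma\in\Gamma_N}\gamma$.

For a tuple $\y$, write $Q(\y):=\frac12((y_i,y_j))_{i,j}$. An
\emph{index} is a pair $(T,\mu)$, where $T$ is a rational symmetric
$r\times r$ matrix congruent to $Q(\mu)$ modulo half-integral matrices.
We require the upper left block $T'$ of size $r-1$ to be positive
semidefinite, with $\ker T'\subset\ker T$. Let $\mu'$ consist of the first
$r-1$ entries of $\mu$.

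We regard an index as the Gram data of a tuple
$(\x,y)=(x_1,\dots,x_{r-1},y)$. A \emph{translation} is a substitution
$y\mapsto y+\sum n_ix_i$ with $n_i\in\Z$. Write $y=y^\parallel+y^\perp$,
where $y^\parallel$ lies in the quadratic space
$V_{T'}:=\Q^{r-1}/\ker T'$ spanned by $\x$. Then $T\geq0$ if and only if
$Q(y^\perp)\geq0$.

Fix $(T',\mu')$. The elements $(\mu_i,x_i)$ generate an isotropic subgroup
$I_0$ of $L^\vee/L\oplus(V_{T'},-Q)$, and
$\mathsf D:=I_0^\perp/I_0$ is a finite quadratic module. Put
$n:=Q(y^\perp)$ and $\nu:=(\mu_r,y^\parallel)$. This identifies
translation orbits of indices with pairs $(n,\nu)$ such that
$\nu\in\mathsf D$ and $n\equiv Q(\nu)\pmod\Z$. A translation-invariant
Fourier series $g$ therefore has theta components
\[
 g_{T',\mu'}=\sum_{n,\nu}g(n,\nu)\,q^n\,\mathfrak e_\nu .
\]
By the theta decomposition, the Fourier--Jacobi coefficients of $g$ are
weakly holomorphic Jacobi forms exactly when each $g_{T',\mu'}$ is a
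weakly holomorphic modular form of weight $r-\frac12\rk T'$ for the Weil
representation of $\mathsf D$. We call $g$ \emph{symmetric} if it is
supported on $T\geq0$ and invariant under $\GL_r(\Z)$. The action is
$(\gamma g)(T,\mu)=g({}^t\gamma T\gamma,\mu\gamma)$.

\subsection{Definition of syzygies}
Let $s=(F_{T',\mu'})$ be a finite family of weakly holomorphic forms with
integer coefficients. We require $F_{T',\mu'}$ to have weight
$2-r+\frac12\rk T'$ for the dual Weil representation of $\mathsf D$. Let
$s(T,\mu)$ be its coefficient at $(-n,\nu)$, and put
\[
 s[g]:=\sum_{T',\mu'}\langle F_{T',\mu'},g_{T',\mu'}\rangle,
 \qquad
 s(g):=\CT s[g]=\sum s(T,\mu)\,g(T,\mu).
\]
Here and below, sums involving $s(T,\mu)$ run over translation orbits.
Only finitely many orbits with $T\geq0$ have $s(T,\mu)\neq0$. If $g$ has
weakly holomorphic Jacobi coefficients, then $s[g]$ has weight $2$ and
level one, so $s(g)=0$.

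\begin{definition}
The family $s$ is a \emph{syzygy} if the numbers $s(T,\mu)$ sum to zero
over every $\GL_r(\Z)$-orbit of semidefinite indices. Equivalently,
$s(g)=0$ for every symmetric series $g$ with coefficients in any ring.
\end{definition}

\subsection{The pairing}
Let $\vartheta_0$ be the genus-$r$ theta series of the Leech lattice. Let
$\vartheta_0+48\vartheta_1$ be that of the Niemeier lattice with root
system $A_1^{24}$. The constant term of $\vartheta_0$ is $1$, and the
Fourier--Jacobi coefficient of $\vartheta_1$ at $T'=0$ is $\Delta$. Hence
$1/\vartheta_0$ has a symmetric expansion, and $1/\vartheta_1$ has an
expansion with weakly holomorphic Jacobi coefficients. Let
$D_j\subset X^*$ be the affine open set where $\vartheta_j\neq0$.

For an $A$-algebra $R$, put
$\cH_R:=H^1(X_R^*,\omega^r)\otimes\Z[(L^\vee/L)^r]$. The restriction of
$\xi\in\cH_R$ to $D_0\cup D_1$ is represented by a section $g_\xi$ over
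$D_0\cap D_1$. This section has the form $f/(\vartheta_0\vartheta_1)^k$,
so it has an expansion. For a syzygy $s$, define
\[
 \langle\xi,s\rangle:=s(\Tr g_\xi)\in R.
\]
Sections over $D_j$ are $R$-linear combinations of quotients
$f/\vartheta_j^k$ defined over $A$. The trace of such a quotient is
symmetric for $j=0$ and has Jacobi coefficients for $j=1$. So the pairing
is well defined. It commutes with base change.

\section{Proof of Theorem~\ref{thm:dual}}\label{sec:dual}

We use three known results.
\begin{itemize}
\item Spaces of weakly holomorphic forms for Weil representations have
 bases with integer coefficients \cite{McG}.
\item A formal Laurent series with the correct parity under
 $\nu\mapsto-\nu$ is modular if its product with every weakly holomorphic
 form of dual weight and type has constant term zero
 \cite[Theorem~3.1]{Bor99}.
\item A symmetric formal series whose Fourier--Jacobi coefficients are
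 Jacobi forms is a Siegel modular form. This holds for every
 representation with finite image and every cogenus \cite{BWR}.
\end{itemize}

Let $\xi\in\cH_\C^{\Gamma_N}$ pair to zero with all syzygies. We must show
that $\xi=0$. All sections below are taken to be $\Gamma_N$-invariant.

Choose level-one forms $a_1,\dots,a_e$ of the same weight $k$ with no
common zero on $X^*_\C$, where $k$ is so large that
$H^1(X^*_\C,\omega^{r+k})=0$. Consider the exact sequence
\[
 0\longrightarrow\omega^r\longrightarrow(\omega^{r+k})^{e}
 \xrightarrow{\ d\ }(\omega^{r+2k})^{\binom e2},
 \qquad d(G)=(a_iG_j-a_jG_i)_{i<j}.
\]
The class $\xi$ is the boundary of a global section $\gamma$ of the image
of $d$. Lift $\gamma$ to $G^0$ over $D_0$ and to $G^1$ over $D_1$. Then
$G^1_j-G^0_j=a_jg$, where $g$ represents $\xi$.

The map sending a family $s$ to its orbit sums is defined over $\Q$, so
its complex kernel is spanned by syzygies. The functional $s\mapsto s(g)$
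vanishes on that kernel and hence factors through the orbit sums. In other
words, there is a symmetric series $g^0$ with $s(g)=s(g^0)$ for all
families $s$. The series $g^1:=g-g^0$ is invariant under $y\mapsto-y$. By
the modularity criterion, it has weakly holomorphic Jacobi coefficients.
Now
\[
 G_j:=G^0_j+a_jg^0=G^1_j-a_jg^1 .
\]
The first expression shows that $G_j$ is symmetric. The second shows that
its Fourier--Jacobi coefficients are Jacobi forms; they are holomorphic
because $G_j$ is supported on $T\geq0$. Hence each $G_j$ is a Siegel
modular form. Since $d(G)=\gamma$, we conclude that $\xi=0$. \qed

\section{The Shimura cocycle}\label{sec:cocycles}

From now on, $R:=A[\zeta_p]/\ell^t$ and $\log:=\log_\ell$. In $R$ we have
$p=1$ and $\log(-1)=0$. For an element $\eta$ of a module over a group, we
write $\partial\eta(g):=g\eta-\eta$ and call $\eta$ a \emph{primitive} of
$\partial\eta$.

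\subsection{Cocycles on flag varieties}
Let $G:=\Symp_{2r}(\F_p)$, with symplectic basis $e_i,f_i$. Let $P$ be the
stabilizer of $\Pi_0:=\langle e_1,\dots,e_r\rangle$. Let $U\subset P$ be
the maximal unipotent subgroup that is upper triangular on $\Pi_0$. The
simple root subgroups $G_i\cong\SL_2(\F_p)$ act on
$\langle e_i,e_{i+1}\rangle$ for $i<r$, and on $\langle e_r,f_r\rangle$
for $i=r$.

Let $\Omega$ be either the $G$-set of Lagrangians or the
$\GL_r(\F_p)$-set of lines in $\F_p^r$. For $\Pi\in\Omega$, choose a
generator $v_\Pi$ of $\det\Pi$ as follows. For a coordinate subspace, take
the wedge of its standard basis vectors, and then extend $U$-equivariantly.
Define a cocycle
\[
 c_\Omega(g):=\sum_{\Pi\in\Omega}\log(gv_\Pi/v_{g\Pi})\,[g\Pi]\in R[\Omega].
\]
It vanishes on $U$. For Lagrangians, it represents the corestriction from
$P$ to $G$ of $\log\det(\,\cdot\,|\Pi_0)\,[\Pi_0]$.

Let $h$ be a Borel-invariant element of an $R[\SL_2(\F_p)]$-module. Let
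$c_1(h)$ be the image of $c_{\mathbb P^1}$ under the equivariant map
$[\langle e_1\rangle]\mapsto h$. Put $\mathsf Th:=\sum_nnwh$, where $n$
runs over the upper unipotent matrices and $w$ is the Weyl element. Then
\begin{equation}\label{eq:c1}
 c_1(h)\bigl(\mathrm{diag}(a,a^{-1})\bigr)=\log(a)\,(h-\mathsf Th).
\end{equation}
If $h$ is $\SL_2(\F_p)$-invariant, then $c_1(h)$ is a homomorphism, so it
is zero.

\begin{lemma}\label{lem:flag}
For a coordinate subspace $\Pi$, let $[U\Pi]\in R[\Omega]$ be the sum of
the points of its cell. Let $k_\Pi$ be the weight of the $i$-th simple
coroot on $\det\Pi$. Then
\[
 c_\Omega|_{G_i}=\sum_{k_\Pi>0}k_\Pi\,c_1([U\Pi]).
\]
\end{lemma}

\begin{proof}
Let $U^i\subset U$ be the unipotent radical of the minimal parabolic
containing $G_i$. It is normalized by $G_i$. For $g\in G_i$, the ratio
$gv_\Pi/v_{g\Pi}$ is therefore constant on $U^i$-orbits.

If $k_\Pi=0$, then $G_i$ fixes $v_\Pi$, and the cell contributes nothing.
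The other cells come in pairs $U\Pi$, $Uw\Pi$ with $k_\Pi>0$. Such a pair
is the disjoint union of the $U^i$-orbits $\gamma U\Pi$, where $\gamma$
runs over $1$ and the elements $nw$ of $G_i$. We have
$v_{\gamma\Pi}=\pm\gamma v_\Pi$ for these $\gamma$. So the ratio on
$\gamma U\Pi$ is, up to sign, the $k_\Pi$-th power of the corresponding
ratio on $\mathbb P^1$.
\end{proof}

\subsection{The Shimura functional}\label{sec:functional}
Let $\cM$ be the module of weakly holomorphic forms of weight $2$ for
$\Gamma(p)$ over $\Z[1/(6p),\zeta_p]$, tensored with $R$. The affine curve
$Y(p)$ covers the $j$-line, and its stabilizers in $\SL_2(\F_p)$ have
order dividing $12$. Hence $H^1(\SL_2(\F_p),\cM)=0$, and the invariants of
$\cM$ are spanned by reductions of forms of level one. Those forms have
constant term zero. For a cocycle $e$ with values in $\cM$, we may
therefore define
\[
 \Res(e):=\CT(\eta),\qquad\text{where }\partial\eta=e .
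\]
For a form $h$ of level $\Gamma_0(p)$, put $\Sh(h):=\Res(c_1(h))$. On cusp
forms this is the Serre pairing with the Shimura class, up to
normalization; we use only the definition. If $h$ has integer
coefficients, the construction takes place over $\Z[\zeta_p]/\ell^t$ and
requires only $\ell\geq5$.

\subsection{The finite Weil representation}
Let $\bL$ be a nondegenerate quadratic space of dimension $2d$ over
$\F_p$. Put $\varepsilon=1$ if it is split and $\varepsilon=-1$ otherwise.
The Weil representation of $G$ acts on the module $W$ of functions
$\bL^r\to R$ as follows:
\begin{itemize}
\item $a\in\GL_r(\F_p)$ acts by $(a\varphi)(\y)=\varphi(\y a)$;
\item a symmetric matrix $\beta$ acts by $\zeta_p^{-\tr\beta Q(\y)}$;
\item the Weyl element of $G_r$ acts by $\varepsilon p^{-d}$ times the
 Fourier transform in $y_r$.
\end{itemize}

For $J\subset\{1,\dots,r\}$, let $\one_J$ be the characteristic function
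of the totally isotropic tuples $\y$ such that
$y_j\notin\langle y_1,\dots,y_{j-1}\rangle$ exactly when $j\in J$. It is
invariant under the Borel subgroup and under $\mathrm O(\bL)$. We write
$\one_J$ as a formal tensor, with a symbol $\iota$ in the positions
$j\in J$ and a symbol $\delta$ elsewhere. Put
$\varphi_i:=\one_{\{1,\dots,r\}-\{i\}}$.

Let $c$ be the image in $W$ of the Lagrangian cocycle under
$[\Pi_0]\mapsto\one_\emptyset$. Let $c'$ be the image of the cocycle on
lines under the $\GL_r$-equivariant map that sends a line $\kappa$ to the
characteristic function of the totally isotropic maps $\y:\F_p^r\to\bL$
with kernel $\kappa$. This map sends $[U\langle e_i\rangle]$ to
$\varphi_i$.

\begin{prop}\label{prop:cocycle}
If $\varepsilon=-1$, then:
\begin{enumerate}[(a)]
\item $c|_{G_r}=(-1)^{r-1}c_1(\varphi_r)$;
\item $c=2(-1)^{r-1}c'$ on the image of $\GL_r(\Z)$;
\item $\sum_i\varphi_i$ is $P$-invariant, and $\varphi_i$ is
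 $G_r$-invariant for $i<r$.
\end{enumerate}
If $\varepsilon=1$, then $r!\,c$ is a coboundary.
\end{prop}

\begin{proof}
Let $\mathsf T_i$ be the operator $\mathsf T$ of $G_i$. For $i<r$, it sums
a function over the $p$ substitutions
$(y_i,y_{i+1})\mapsto(y_{i+1}+ay_i,y_i)$, up to signs. These substitutions
change the pattern in positions $i,i+1$ as follows:
\begin{itemize}
\item $(\delta,\delta)$ and $(\iota,\iota)$ are always preserved;
\item $(\delta,\iota)$ always becomes $(\iota,\delta)$;
\item $(\iota,\delta)$ becomes $(\delta,\iota)$ once and is preserved
 $p-1$ times.
\end{itemize}
Since $p=1$ in $R$, the operator $\mathsf T_i$ exchanges the two tensor
factors. In the last variable, for a totally isotropic subspace $\Xi$,
\begin{equation}\label{eq:T}
 \mathsf T\one_\Xi
 =\varepsilon p^{1-d}|\Xi|\,\one_{\Xi^\perp\cap\{Q=0\}}
 =\varepsilon\,\one_{\Xi^\perp\cap\{Q=0\}}.
\end{equation}
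Thus $\mathsf T_r$ replaces a last factor $\delta$ by
$\varepsilon(\delta+\iota)$.

For $I\subset\{1,\dots,r\}$, let $\Pi_I$ be spanned by the $e_i$ with
$i\in I$ and the $f_i$ with $i\notin I$. Its cell is obtained from
$\{\Pi_0\}$ by applying the $\mathsf T_i$ along a reduced word. In this
process, $\mathsf T_r$ is applied only when the last factor is $\delta$.
The image of $[U\Pi_I]$ in $W$ is therefore
\[
 \Phi_I=\bigotimes_{i\in I}\delta\otimes
 \bigotimes_{i\notin I}\varepsilon(\delta+\iota).
\]

Suppose that $\varepsilon=-1$, and apply Lemma~\ref{lem:flag}. For $G_r$,
the positive weight is $1$, and it occurs when $r\in I$. Since
$\sum_{I\ni r}\Phi_I=(-1)^{r-1}\varphi_r$, we obtain (a).

For $i<r$, the positive weight is $2$, and it occurs when $i\in I$ and
$i+1\notin I$. The sum of these $\Phi_I$ is
\[
 (-1)^{r-1}\bigl(\varphi_i+\one_{\{1,\dots,r\}-\{i,i+1\}}\bigr).
\]
The second term is $G_i$-invariant, and $c'|_{G_i}=c_1(\varphi_i)$. So the
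two cocycles in (b) agree on each $G_i$ with $i<r$. Both vanish on
diagonal matrices with entries $\pm1$, and (b) follows.

In (c), the sum is the characteristic function of the totally isotropic
tuples of rank $r-1$. A tensor with last factor $\iota$ lies in the image
of $1+\mathsf T_r$, which is the trace to $G_r$.

Now suppose that $\varepsilon=1$. On the diagonal torus $\mathcal T$, we
have $c(a)=\sum_i\log(a_i)\,\Upsilon_i$, where
$\Upsilon_i=\sum_{I\ni i}\Phi_I-\sum_{I\not\ni i}\Phi_I$. The $i$-th factor
of $\Upsilon_i$ is $-\iota$, so $\Upsilon_i(\y)=0$ when $y_i=0$. Hence
$c(a)(\y)=0$ whenever $a$ fixes $\y$. By Shapiro's lemma,
$c|_{\mathcal T}$ is a coboundary. The class of $c$ is thus killed by
$[G:\mathcal T]$, which equals $2^rr!$ in $R$.
\end{proof}

\section{Derived Hecke operators on theta series}\label{sec:hecke}

\subsection{Description by cocycles}
Let $X'$ be the compactification of level $Np$ with the same cone
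decomposition as $X$. The cover $X'_R\to X_R$ has group $G$, and its
inertia groups are $p$-groups. A cocycle $G\to H^0(X'_R,\omega^r)$
therefore has primitives locally on $X$. Their differences define a class
in $H^1(X_R,\omega^r)$. This is the Hochschild--Serre edge map, and it
takes corestriction to trace. So $T_{p,N}f$ is the class of the image of
the Lagrangian cocycle under $[\Pi_0]\mapsto f(p\tau)$. We fix signs by
this description. Nothing is lost by working over $R$, which is faithfully
flat over $A/\ell^t$.

The cuspidal subsheaf of $\omega^r$ has no higher direct images on the
minimal compactification, and its direct image commutes with base change
\cite[Section~8.2]{AIP}, \cite{Lan}. Apply this at levels $N$ and $Np$.
It follows that a cocycle of cusp forms has a cuspidal primitive over the
preimage of each affine open subset of $X^*$. Its class thus lifts to
$H^1(X^*_R,\omega^r)$.

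Let $M$ be a positive definite even lattice of rank $2r$ and level
dividing $N$, and put $\Lambda:=(M,pQ)$. Let $\bL$ be the $p$-part of
$\Lambda^\vee/\Lambda$, viewed as a quadratic space over $\F_p$. Its sign
is $\chi_M(p)$. For $y\in\Lambda^\vee$, let $\bar y$ be its image in $\bL$
and $\mu(y)$ its image in the prime-to-$p$ part. By the transformation law
of theta series, the map
\[
 \theta_\Lambda(\varphi):=\sum_{\y\in(\Lambda^\vee)^r}
 \varphi(\bar\y)\,e^{2\pi i\tr Q(\y)\tau}\,\mathfrak e_{\mu(\y)}
 \qquad(\varphi\in W)
\]
is $G$-equivariant and takes $\Gamma_N$-invariant values. The components
of $\theta_\Lambda(\one_\emptyset)$ are the forms $\theta_{M,\mu}(p\tau)$.
Hence $\theta_\Lambda\circ c$ represents $(T_{p,N}\theta_{M,\mu})_\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
This now follows from the last assertion of
Proposition~\ref{prop:cocycle}.
\end{proof}

\subsection{The pairing with a syzygy}\label{sec:pairing}
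Assume that $\chi(p)=-1$, and write $\theta_S:=\theta_{\Lambda_S}$.

\begin{definition}\label{def:cusp}
The \emph{type} of $\x\in(\Lambda_S\otimes\Q)^{r-1}$ consists of the
$K^p$-orbit of its image in $(L\otimes\A_f^p)^{r-1}$ and the isometry
class of the pair $(\Lambda_S\otimes\Z_p,\x)$. A cycle $C=\sum n_SS$ is
\emph{cuspidal} if $\sum_Sn_S\,\#\{\x\text{ of a given type}\}=0$ for
every type.
\end{definition}

Let $C$ be cuspidal and put $\theta_C:=\sum n_S\theta_S$. Every linearly
dependent $r$-tuple is $\GL_r(\Z)$-equivalent to a tuple $(\x,0)$. Thus
$\theta_C(\varphi)$ has no singular Fourier coefficients when $\varphi$ is
$\mathrm O(\bL)$-invariant. The space of such $\varphi$ is $G$-stable, so
the $\theta_C(\varphi)$ are cusp forms. The cocycle $\theta_C\circ c$
therefore defines a class $\xi_C\in\cH_R^{\Gamma_N}$.

Call a tuple $\y$ in $\Lambda_S^\vee$ \emph{admissible} if $Q(\y)$ is
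$p$-integral. It then determines an exact sequence
\[
 0\longrightarrow E_\y\longrightarrow\Z\y\otimes\F_p\longrightarrow
 \Xi_\y\longrightarrow0,
\]
where $\Xi_\y\subset\bL_S$ is the span of $\bar\y$. This span is totally
isotropic, so its dimension is at most $r-1$. For an admissible $r$-tuple,
put $s(\y):=s(Q(\y),\mu(\y))$.

Call an admissible $(r-1)$-tuple $\x$ \emph{good} if $\dim\Xi_\x=r-1$. Put
\begin{equation}\label{eq:hx}
 h_\x:=\sum_{\substack{y\in\Lambda_S^\vee/\Z\x\\ \bar y\in\Xi_\x}}
 F_{\nu(\x,y)}\,q^{Q(y^\perp)},
 \qquad
 h_S:=\sum_{\x\text{ good}}h_\x=s[\theta_S(\varphi_r)],
\end{equation}
where the $F_\nu$ are the components of $F_{Q(\x),\mu(\x)}$.

Next let $\y$ be a linearly independent admissible $r$-tuple with
$\dim E_\y=1$. Let $\kappa(\y)$ be the generator of $E_\y$ whose last
nonzero coordinate in the basis $\y$ is $1$. For each lattice $\Z\y$, fix
a generator $\kappa_{\Z\y}$ of the same line. Put
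\[
 \epsilon(\y):=\log\bigl(\kappa(\y)/\kappa_{\Z\y}\bigr),
 \qquad
 \cE_S:=\sum_\y s(\y)\,\epsilon(\y),
\]
with $\epsilon=0$ on all other tuples. The definition of $c'$ gives
\begin{equation}\label{eq:eps}
 \epsilon(\y\gamma)-\epsilon(\y)=c'(\gamma)(\bar\y)
\end{equation}
for $\gamma\in\GL_r(\Z)$ and linearly independent $\y$.

\begin{prop}\label{prop:analytic}
For every syzygy $s$, we have $\CT(h_S)=0$ in $R$, and
\[
 \langle\xi_C,s\rangle
 =(-1)^{r-1}n_0\sum_Sn_S\bigl(\Sh(h_S)-2\cE_S\bigr).
\]
\end{prop}

\begin{proof}
Let $H\subset U$ be the unipotent radical of the stabilizer of
$\langle e_1,\dots,e_{r-1}\rangle$, and let $e_H$ be the average over $H$.
Let $g$ be a section of level $Np$ over $D_1$ in characteristic zero. The
theta components of $e_H\Tr g$ are weakly holomorphic forms for
$\Gamma(p)$, and their formation commutes with $G_r$. Reducing modulo
$\ell^t$, we get a $G_r$-equivariant map $g\mapsto s[e_H\Tr g]$ into $\cM$.
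Likewise, $\varphi\mapsto s[\theta_S(\varphi)]$ is a $G_r$-equivariant map
$W^H\to\cM$.

By Proposition~\ref{prop:cocycle}(c), the series
$\theta_S(\sum_i\varphi_i)$ is symmetric, and $s[\theta_S(\varphi_i)]$ is
$G_r$-invariant for $i<r$. All of these have $s(\,\cdot\,)=0$, and hence
$\CT(h_S)=0$.

Choose cuspidal primitives of $\theta_C\circ c$ over $D_0$ and $D_1$, and
let $\eta_0,\eta_1$ be their traces under $\Gamma_N$. Then
$\partial\eta_j=n_0\,\theta_C\circ c$. Since $c$ vanishes on $U$, each
$\eta_j$ is $U$-invariant. It thus has a translation-invariant expansion
supported on indices, and
\[
 \langle\xi_C,s\rangle=s(\eta_1)-s(\eta_0).
\]
By Proposition~\ref{prop:cocycle}(a), the form $s[\eta_1]\in\cM$ is a
primitive of $(-1)^{r-1}n_0\sum n_Sc_1(h_S)$. Therefore
\[
 s(\eta_1)=(-1)^{r-1}n_0\sum n_S\,\Sh(h_S).
\]
The expansions of $\eta_0$ and $\theta_C\circ c$ are supported on $T>0$.
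By Proposition~\ref{prop:cocycle}(b) and \eqref{eq:eps}, the series
\[
 \eta_0-2(-1)^{r-1}n_0\sum_Sn_S\sum_{\y\in(\Lambda_S^\vee)^r}
 \epsilon(\y)\,e^{2\pi i\tr Q(\y)\tau}\,\mathfrak e_{\mu(\y)}
\]
is symmetric. So $s(\eta_0)=2(-1)^{r-1}n_0\sum n_S\cE_S$.
\end{proof}

\part{Borcherds products and higher Chow cycles}

\section{Special cycles and supersingular loci}\label{sec:ss}

This section recalls known results. In it and in the next section, $L$ is
any even lattice of signature $(n,2)$ with $n\geq1$. The prime $p$ is odd,
$L$ is self-dual at $p$, and the level is hyperspecial at $p$. We also
write $Y$ for the smooth model over $\Z_{(p)}$. Let $\cL$ be its
tautological line bundle. The cited statements for $\mathrm{GSpin}$ pass
to $\SO$ on dividing by the center.

\subsection{Special cycles}
We use the following facts from \cite[Section~5]{MP} and \cite{HM}.

\begin{enumerate}
\item[(G1)] For $T\geq0$ of size $k$, there is a finite unramified map
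$Z(T,\mu)\to Y$. It classifies $k$-tuples of special quasi-endomorphisms
with Gram matrix $T$ in the cosets $\mu$, and it depends only on the
$\GL_k(\Z)$-orbit of $(T,\mu)$. Its generic fiber is a disjoint union,
over the $K$-orbits of adelic tuples $\x$ with these invariants, of the
Shimura varieties $Y_\x$ of the orthogonal complements $L_\x$. If $\det T$
is a $p$-adic unit, the same holds over $\Z_{(p)}$.

\item[(G2)] Let $y$ be a special endomorphism over a closed subscheme with
ideal $\mathcal J$. The obstruction to deforming it is a map
$o_y:\cL\to\mathcal J/\mathcal J^2$. It is $\Z_{(p)}$-linear in $y$, and it
is compatible with restriction and with embeddings of lattices. If
$\det T$ is a unit, the $o_{y_i}$ identify the conormal bundle of
$Z(T,\mu)$ with $\cL^{\oplus k}$.
\end{enumerate}

An \emph{input form} is a weakly holomorphic form $F$ of weight $1-n/2$
for the dual Weil representation of $L$. Suppose that its coefficients
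$c(m,\mu)$ are integers, and put
\[
 Z(F):=\sum_{m>0,\,\mu}c(-m,\mu)Z(m,\mu),\qquad
 \cZ(F):=\cO(Z(F))\otimes\cL^{-c(0,0)}.
\]
The line bundle $\cZ(F)$ is torsion on $Y_\Q$
\cite{Bor98}, \cite[Theorem~A]{HM}. By a \emph{Borcherds product} of $F$,
we mean a trivialization $\Psi$ of $\cZ(F)^{-1}$. Equivalently, it is a
rational section of $\cL^{c(0,0)}$ with divisor $Z(F)$.

\subsection{The supersingular locus}
Let $V'$ be the positive definite quadratic space that agrees with $L_\Q$
away from $p$ and $\infty$. A \emph{vertex lattice} is an integral lattice
$\Lambda\subset V'_p$ with $p\Lambda^\vee\subset\Lambda$. This convention
is dual to that of \cite{HP}. The space $\bL=\Lambda^\vee/\Lambda$, with
the form $pQ$, is nonsplit of even dimension $2d\geq2$.

\begin{enumerate}
\item[(G3)] The completion of $Y$ along its geometric supersingular locus
is
\[
 \SO(V')(\Q)\backslash\bigl(\RZ\times\SO(V')(\A_f^p)/K^p\bigr),
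\]
compatibly with special cycles \cite[Section~7]{HP}. The Rapoport--Zink
space $\RZ$ has two connected components. They are exchanged by the
elements of $\SO(V'_p)$ whose spinor norm has odd valuation.

\item[(G4)] The special cycles $Z(\Lambda)$ of vertex lattices cover the
reduced locus of $\RZ$, and every nonempty intersection of two of them is
again of this form. Each $Z(\Lambda)$ is reduced
\cite[Theorem~B]{LZ}. It is the variety of Lagrangians
$\cK\subset\bL\otimes\cO$ with $\rk(\cK+\cK^{(p)})=d+1$
\cite[Theorem~6.3.1]{HP}. This variety has two components, one in each
component of $\RZ$. They are smooth and projective of dimension $d-1$.

\item[(G5)] At a point of $Z(\Lambda)$, let $\mathbf L$ be the lattice
lifting $\cK$, and let $\Phi$ be the Frobenius. The crystalline
realization is $\Phi\mathbf L$, and its Hodge line is
$p(\mathbf L+\Phi\mathbf L)/p\Phi\mathbf L$
\cite[Section~6.2]{HP}, \cite[Section~2]{LZ}. The de Rham realization of
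$p\Lambda^\vee$ therefore identifies $\cL$ with
$(\cK+\cK^{(p)})/\cK^{(p)}$.

\item[(G6)] The uniformization takes Frobenius on points to
$\mathbf L\mapsto\Phi\mathbf L$, with trivial action on the adelic factor
\cite[Proposition~1.4.4]{Kis}. Hence the components in (G4), their special
endomorphisms, and the identifications in (G4) and (G5) are defined over
$\F=\F_{p^2}$ at every level $K^p$.
\end{enumerate}

A \emph{stratum} $S$ is a component of some $Z(\Lambda)$, together with an
adelic coset. It determines a global lattice $\Lambda_S\subset V'$. We use
the notation $\bar y$, $\Xi_\y$, $E_\y$ of Section~\ref{sec:hecke} for all
strata. A cycle $Z(\y)$ meets $S$ only if $\y$ is an admissible tuple in
$\Lambda_S^\vee$. In that case $\Lambda+\Z_p\y$ is a vertex lattice. By
(G4), the scheme-theoretic intersection is the stratum
\[
 S_{\Xi_\y}:=\{\cK\supset\Xi_\y\}\subset S,
\]
which has codimension $\dim\Xi_\y$.

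The strata with $d=1$ are the superspecial points $z$. For these, (G5)
gives a bijection from the anisotropic plane $\bL_z$ to the $\F$-line
$\cL_z$. The quadratic form becomes a norm
$\Vert\cdot\Vert:\cL_z\to\F_p$ with
$\Vert av\Vert=\Nm(a)\Vert v\Vert$. We extend it to the powers of $\cL_z$.

On any stratum, the lines $\cK/(\cK\cap\cK^{(p)})$ and
$\cK^{(p)}/(\cK\cap\cK^{(p)})$ are dual. Thus
\begin{equation}\label{eq:L2}
 \cL^2\cong(\det\cK)^{1-p}.
\end{equation}
At a superspecial point, write $\cK=(\Xi\otimes\F)\oplus\F v$. Let $v'$ be
the conjugate of $v$. The $(1-p)$-th power of a generator of $\det\cK$ is
$v^2/(v,v')$, up to an element of norm one. Since
$\Vert v\Vert=Q(v+v')=(v,v')$, this element has norm $1$.

\section{Proof of Theorem~\ref{thm:borcherds}}\label{sec:borcherds}

Take $p$ so large that $\Psi$ extends to a trivialization over $\Z_{(p)}$
and every $m>0$ with $c(-m,\mu)\neq0$ is a $p$-adic unit. For a stratum
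$S$ and an admissible $y\in\Lambda_S^\vee$, put
$c(y):=c(-Q(y),\mu(y))$.

Let $z$ be superspecial. Define
\[
 h_z:=\sum_{y\in\Lambda_z^\vee\text{ admissible}}F_{\mu(y)}\,q^{Q(y)},
 \qquad\text{so that}\qquad\CT(h_z)=\sum_yc(y).
\]
The branches of $Z(F)$ at $z$ are the divisors $Z(y)$ with $y\neq0$. The
maps $o_y$ identify the fiber $\cZ(F)^{-1}_z$ with $\cL_z^{\CT(h_z)}$. Let
$\Psi^*(z)$ be the image of $\Psi$. Equivalently, the initial form of
$\Psi$ at $z$ is $\Psi^*(z)\prod_{y\neq0}o_y^{c(y)}$. We put
$\Vert\Psi\Vert_z:=\Vert\Psi^*(z)\Vert$.

\subsection{Supersingular curves}

\begin{prop}\label{prop:curve}
There is a constant $b$, depending only on $p$ and $\log$, such that
\[
 \log\Vert\Psi\Vert_z+\Sh(h_z)-b\,\CT(h_z)
\]
is constant on the superspecial points of every one-dimensional stratum.
\end{prop}

\begin{proof}
Let $S$ be such a stratum. Identify $\bL$ with the Hermitian tensors in
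$\F^2\otimes\F^2$. The nonzero isotropic vectors are then the
$e_v:=v\otimes v^{(p)}$, and $(e_v,e_w)=\pm\Nm\det(v,w)$. We have
$S=\mathbb P(\F^2)$. Its superspecial points are the rational points
$[v]$, and $[v]$ corresponds to the line $\F_pe_v$.

The stabilizer of $\Lambda$ in $\mathrm{Spin}(V'_p)$ induces an action of
$\SL_2(\F)$ on $S$ and $\cL|_S$. This action respects the maps $o_y$ and
the norms. By \eqref{eq:L2}, $\cL|_S\cong\cO(p-1)$. This isomorphism is
equivariant because $\SL_2(\F)$ is perfect. We scale it so that
$\Vert\sigma\Vert_{[v]}=\Nm\sigma(v)$ for all local sections $\sigma$ and
all $v$.

Along $S$, the bundle $\cZ(F)^{-1}$ is the product of $\cL^{c(0,0)}$ and
the $\cO(-Z(y))^{c(y)}$. If $\bar y=0$, then $o_y$ identifies
$\cO(-Z(y))|_S$ with $\cL$. If $\bar y=e_{w_y}$, then
$\cO(-Z(y))|_S=\cO(-[w_y])$. So $\Psi|_S$ is a rational section of a power
of $\cL$ with known divisor, and
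\[
 \Psi|_S=\gamma\prod_{\bar y\neq0}\det(w_y,\,\cdot\,)^{c(y)}
 \qquad\text{for some }\gamma\in\F^\times.
\]

Let $z=[v]$, and put $e:=e_v$ and $\lambda:=\F_pe$. For $\bar y\in\lambda$,
the restriction of $o_y$ to the tangent line $T_zS$ depends linearly on
$\bar y$. It is nonzero when $\bar y\neq0$, since $Z(y)\cap S$ is reduced.
The ratio $\det(v,\,\cdot\,)/o_e$ at $z$ lies in the fiber of $\cO(p)$. By
equivariance, its value $\gamma_0$ at $v$ does not depend on $v$.

If $\bar y=ae$, then $w_y=\alpha v$ with $\Nm\alpha=a$. The corresponding
ratio is $\alpha\gamma_0/a$, whose norm is $\Nm(\gamma_0)/a$. It follows
that
\begin{equation}\label{eq:curve}
 \log\Vert\Psi\Vert_z=\log\Nm\gamma+\sum_yc(y)\,g_e(\bar y).
\end{equation}
Here $g_e$ is supported on the nonzero isotropic vectors, with
\[
 g_e(\bar y)=\log(\bar y,e)\quad(\bar y\notin\lambda),\qquad
 g_e(ae)=\log\Nm\gamma_0-\log a .
\]

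The number $\Nm\gamma_0$ depends only on $p$. Indeed, it is unchanged when
we add a self-dual summand to $L_p$, and any two self-dual $\Z_p$-lattices
are summands of a third. In rank greater than $4$, the group $\SO(V'_p)$
is transitive on the one-dimensional strata of $\RZ$.

Now consider the Weil representation $W$ of $\SL_2(\F_p)$ on functions on
$\bL$. The map $\Theta(\varphi):=\langle F,\theta_{\Lambda_S}(\varphi)\rangle$
from $W$ to $\cM$ is equivariant, and $\Theta(\one_\lambda)=h_z$. The sum
in \eqref{eq:curve} is $\CT\Theta(g_e)$. Let $\delta$ and $\iota$ be the
characteristic functions of $0$ and of the nonzero isotropic vectors.
Consider the cocycle
\[
 f_e:=c_1(\one_\lambda)+\partial g_e-c_1(\delta).
\]
It vanishes on the upper unipotent matrices. By \eqref{eq:c1} and
\eqref{eq:T}, its value at $\mathrm{diag}(a,a^{-1})$ is $\log a$ times
\[
 2\cdot\one_\lambda+(\iota+2\delta-2\cdot\one_\lambda)-(2\delta+\iota)=0 .
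\]
So $f_e$ vanishes on the Borel subgroup $\mathcal B$. Hence
$f_e=\partial k_e$, where
\[
 k_e:=-\frac1{p+1}\sum_{g\in\SL_2(\F_p)/\mathcal B}f_e(g).
\]

The function $k_e$ is $\mathcal B$-invariant. It is therefore supported on
isotropic vectors and invariant under scaling. The assignment
$e\mapsto k_e$ is $\mathrm O(\bL)$-equivariant, and the stabilizer of $e$
is transitive on the isotropic lines other than $\lambda$. Thus
\[
 k_e=b\,\one_\lambda+b_1\delta+b_2\iota,
\]
with constants that depend only on $p$ and $\log$. Applying
$\Res\circ\,\Theta$ to $f_e=\partial k_e$ gives
\[
 \Sh(h_z)+\CT\Theta(g_e)-b\,\CT(h_z)
 =\Sh(\Theta(\delta))+\CT\Theta(b_1\delta+b_2\iota).
\]
The right-hand side is independent of $z$. Now use \eqref{eq:curve}.
\end{proof}

\subsection{Connectedness}
Suppose that $L$ has a positive definite unimodular summand of rank $24$
and that $K$ is the full discriminant kernel. Then $Y$ is a stack. This is
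harmless, since the computation above takes place on $\RZ$. We claim that
any two superspecial points are joined by a chain of one-dimensional
strata.

Inside one stratum, superspecial points correspond to maximal isotropic
subspaces of $\bL$, and curves correspond to their hyperplanes. Any two
maximal isotropic subspaces are joined by a chain in which neighbors share
a hyperplane. Two strata that meet have a superspecial point in common. So
the claim holds within each connected component of the supersingular locus.

By (G3) and strong approximation for $\mathrm{Spin}(V')$, the set of these
components is a quotient of
$\Q_{>0}\backslash\A_f^\times/\widehat\Z^\times$. Here we use that $L$ has
a hyperbolic summand at every prime, so that the spinor norm of $K$
contains $\widehat\Z^\times$. This quotient is trivial, which proves the
claim. Proposition~\ref{prop:curve} now gives the theorem in this case.

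\subsection{The general case}
We use the embedding trick of Borcherds~\cite{Bor98}. Let $N_0$ be the
Leech lattice and $N_1$ the Niemeier lattice of type $A_1^{24}$. Their
elliptic theta series satisfy $\theta_1-\theta_0=48\Delta$. Let $Y_j$ be
the Shimura variety of $L\oplus N_j$ at the level just considered. After
multiplying $F$ by an integer, choose a Borcherds product $\Psi_j$ of
$F/\Delta$ on $Y_j$.

Along $Y\to Y_j$, the branches of the divisor are indexed by vectors
$y+v$, with $y$ a special quasi-endomorphism on $Y$ and $v\in N_j$. If
$y\neq0$, the branch restricts to $Z(y)$, and $o_{y+v}$ restricts to
$o_y$. If $y=0$, the branch contains $Y$, and $o_v$ identifies its conormal
bundle with $\cL$. We obtain an isomorphism
\[
 \cZ(F/\Delta)|_Y\cong\cZ(F\theta_j/\Delta).
\]
By construction, it respects the identifications of the fibers at $z$ with
powers of $\cL_z$, for large $p$.

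Hence $\Psi:=(\Psi_1/\Psi_0)|_Y$ is a Borcherds product of $48F$, and
$\Vert\Psi\Vert_z=\Vert\Psi_1\Vert_z/\Vert\Psi_0\Vert_z$. As a point of
$Y_j$, the point $z$ is superspecial with lattice $\Lambda_z\oplus N_j$.
Its weight-two form is therefore $h_z\theta_j/\Delta$. Subtracting the
formulas for $\Psi_1$ and $\Psi_0$ proves the theorem for $48F$. \qed

\section{The higher Chow cycle of a syzygy}\label{sec:cycles}

We return to signature $(2r-2,2)$. We compute $\CH^r(\,\cdot\,,1)$ with the
Gersten complex \cite{Ros}. A chain is a sum of pairs $(Z,\psi)$, where
$Z$ has codimension $r-1$ and $\psi$ is a nonzero rational function on
$Z$. It is a cycle if its total divisor is zero. The boundaries are the
tame symbols.

\subsection{Construction}
Let $s=(F_{T',\mu'})$ be a syzygy. For each piece $Y_\x$ of $Z(T',\mu')$,
define an input form $F_\x$ for $L_\x$ by
\[
 (F_\x)_\lambda:=\sum_{y\in L^\vee/\Z\x,\ y^\perp=\lambda}F_{\nu(\x,y)}
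 \qquad(\lambda\in L_\x^\vee).
\]
Here $L$ is replaced by the appropriate lattice in its genus. This is a
modular form because the pairs $(\nu(\x,y),y^\perp)$ make up an isotropic
subgroup of $\mathsf D\oplus(L_\x^\vee/L_\x,-Q)$ equal to its own
orthogonal complement. Directly from the definition, on $Z(T',\mu')$,
\begin{equation}\label{eq:div}
\begin{split}
 \sum_\x Z(F_\x)&=\sum_{\rk T=\rk T'+1}s(T,\mu)Z(T,\mu),\\
 \sum_\x c_{F_\x}(0,0)\,Y_\x&=\sum_{\rk T=\rk T'}s(T,\mu)Z(T,\mu).
\end{split}
\end{equation}
The sums on the right run over semidefinite indices extending $(T',\mu')$.

Replace $s$ by a multiple. For each of the finitely many $\x$ with $T'>0$,
choose a Borcherds product $\Psi_\x$ of $F_\x$ as in
Theorem~\ref{thm:borcherds}. Let $Y^\times$ be the complement of the zero
section in the total space of $\cL^{-1}$. A superscript $\times$ denotes
pullback to $Y^\times$. Sections of powers of $\cL$ are functions on
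$Y^\times$, so we may form the chain
\[
 \widetilde u_s:=\sum_{\x,\ T'>0}(Y_\x^\times,\Psi_\x),
\]
pushed forward to $Y^\times$.

\begin{prop}\label{prop:cycle}
The chain $\widetilde u_s$ is a cycle. After replacing $s$ by a multiple,
its class is the pullback of some $u_s\in\CH^r(Y,1)$.
\end{prop}

\begin{proof}
By \eqref{eq:div}, the divisor of $\widetilde u_s$ is
$\sum_{T>0}s(T,\mu)Z(T,\mu)^\times$. This vanishes because $s$ is a
syzygy. In the exact localization sequence
\[
 \CH^r(Y,1)\longrightarrow\CH^r(Y^\times,1)\longrightarrow\CH^{r-1}(Y),
\]
the image of $\widetilde u_s$ is $\pm w$, where
$w:=\sum_{T'>0}c_{F_\x}(0,0)Y_\x$. It remains to show that $w$ is torsion.

The syzygy condition on singular orbits gives
\[
 \sum_{T\geq0\text{ singular}}s(T,\mu)\,Z(T,\mu)\cdot
 [\cL^{-1}]^{\,r-1-\rk T}=0\qquad\text{in }\CH^{r-1}(Y),
\]
where brackets denote first Chern classes. The terms with $T'>0$ add up to
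$w$. By \eqref{eq:div}, the terms with a given singular $T'$ add up to the
push-forward of $\sum_\x[\cL^{-1}]^{\,r-2-\rk T'}\cdot[\cZ(F_\x)]$. This is
torsion by the theorem of Borcherds.
\end{proof}

\subsection{Restriction to a supersingular component}
Let $p$ be large with $\chi(p)=-1$. We may assume that all the data above
extend over $\Z_{(p)}$. We may also assume that the finitely many positive
definite $T$ and $T'$ that occur in $s$ have unit determinant. For a good
tuple $\x$ in $\Lambda_S^\vee$, the intersection $Z(\x)\cap S$ is a
superspecial point $z_\x$ of $Y_\x$.

\begin{prop}\label{prop:geometric}
For every component $S$ of the supersingular locus,
\[
 \log\Reg_S(u_s)=\sum_{\x\text{ good}}\log\Vert\Psi_\x\Vert_{z_\x}+2\cE_S .
\]
\end{prop}

\begin{proof}
We work over $\F$, with the Gersten complex modulo $\ell^t$. Constant
factors $\pm1$ may then be ignored. After shrinking $K^p$, which changes
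neither side, we may assume that $S\to Y_\F$ is a closed immersion. Let
$\cN$ be the normal bundle of $S^\times$ in $Y_\F^\times$.

\emph{Step 1: the normal cones.}
Let $\y$ be an admissible tuple with unit Gram determinant. By (G2), over
$S_{\Xi_\y}$ there is an exact sequence of bundles
\[
 0\longrightarrow TZ(\y)\longrightarrow TY\longrightarrow
 (\Z\y\otimes\F_p)^\vee\otimes\cL^{-1}\longrightarrow0 .
\]
The $o_v$ with $v\in E_\y$ vanish on $TS$. So $TS$ maps into
$\Xi_\y^\vee\otimes\cL^{-1}$. The kernel of this map is $TS_{\Xi_\y}$, and
a comparison of ranks shows that it is onto.

Thus the $o_v$, for $v$ in a basis of $E_\y$, are fiberwise independent
linear functions on $\cN$ over $S_{\Xi_\y}^\times$. For $E\subset E_\y$,
let $\cN(\Xi_\y,E)$ be the subbundle on which the $o_v$ with $v\in E$
vanish. The normal cone of $Z(\y)^\times$ along $S^\times$ is then
$\cN_\y:=\cN(\Xi_\y,E_\y)$.

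Restriction to $S^\times$ is specialization to $\cN$, followed by the
inverse of the homotopy isomorphism \cite[Sections~11--12]{Ros}.
Specialization is a map of complexes that commutes with finite
push-forward, and it takes a function to its initial form. It therefore
takes $\widetilde u_s$ to
\begin{equation}\label{eq:spec}
 \sum_\x(\cN_\x,\ini\Psi_\x),\qquad\text{where}\qquad
 \operatorname{div}(\ini\Psi_\x)=\sum_ys(\x,y)\,\cN_{(\x,y)}.
\end{equation}
Here $\x$ and $(\x,y)$ are linearly independent admissible tuples in
$\Lambda_S^\vee$, and $y$ is taken modulo $\Z\x$.

\emph{Step 2: standard chains.}
Let $\y=(\x,y)$ occur in \eqref{eq:spec}. Then $E_\y\neq0$, since
$\dim\Xi_\y\leq r-1$. For a hyperplane $E'\subset E_\y$ and
$\kappa\in E_\y-E'$, put
\[
 \beta_\y(E',\kappa):=\bigl(\cN(\Xi_\y,E'),\,o_\kappa\bigr).
\]
This chain depends only on $\kappa$ modulo $E'$.

Suppose that $\dim E_\y\geq2$. Let $(E',\kappa')$ and $(E'',\kappa'')$ be
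two choices with $E'\neq E''$. We may assume that $\kappa'\in E''$ and
$\kappa''\in E'$. The difference of the two chains is then the tame symbol
of $\pm\{o_{\kappa'},o_{\kappa''}\}$ on $\cN(\Xi_\y,E'\cap E'')$. Two
choices with the same hyperplane can be compared through a different one.
So, modulo boundaries, all choices give the same chain $\beta_{\Z\y}$,
which depends only on the lattice $\Z\y$.

Suppose that $\dim E_\y=1$. Then $z:=S_{\Xi_\y}$ is a point. Let $\cN_z$ be
the part of $\cN$ over $z$, and put
$\beta_{\Z\y}:=\beta_\y(0,\kappa_{\Z\y})$. By the linearity of $o_\kappa$,
\begin{equation}\label{eq:beta}
 \beta_\y(0,\kappa(\y))=\beta_{\Z\y}+
 \bigl(\cN_z,\ \kappa(\y)/\kappa_{\Z\y}\bigr).
\end{equation}

\emph{Step 3: good tuples.}
If $\x$ is good, then $\cN_\x=\cN_{z_\x}$ is given by the tangent space of
$Y_\x$ at $z_\x$. The $o_{x_i}$ vanish on that space, so
$o_{y^\perp}=o_{\kappa(\x,y)}$ there. By the definition of $\Psi_\x^*$,
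\[
 (\cN_\x,\ini\Psi_\x)=\bigl(\cN_{z_\x},\Psi_\x^*(z_\x)\bigr)
 +\sum_ys(\x,y)\,\beta_{(\x,y)}\bigl(0,\kappa(\x,y)\bigr).
\]

\emph{Step 4: the other tuples.}
If $\x$ is not good, write $E_\x=E_0\oplus\F_p\kappa$, where the last
nonzero coordinate of $\kappa$ is $1$. For each $y$, choose a hyperplane
$E_y'\subset E_{(\x,y)}$ with $E'_y\cap E_\x=E_0$. Then
$B_y:=\cN(\Xi_{(\x,y)},E'_y)$ is a divisor in $\cN(\Xi_\x,E_0)$. Its
restriction to $\cN_\x=\{o_\kappa=0\}$ is $\cN_{(\x,y)}$.

Both $\cN_\x$ and $\cN(\Xi_\x,E_0)$ are vector bundles over the smooth
variety $S_{\Xi_\x}^\times$. Restriction from the second to the first is
therefore bijective on Picard groups and on units. It follows that
$\ini\Psi_\x$ extends to a rational function $\psi$ on $\cN(\Xi_\x,E_0)$
with divisor $\sum_ys(\x,y)B_y$. The tame symbol of $\{o_\kappa,\psi\}$
shows that, modulo boundaries,
\[
 (\cN_\x,\ini\Psi_\x)\equiv\sum_ys(\x,y)\,\beta_{(\x,y)}(E'_y,\kappa).
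\]
When $\dim E_{(\x,y)}=1$, we have $\kappa=\kappa(\x,y)$, so
\eqref{eq:beta} applies to these terms as well.

\emph{Step 5: summation.}
For a fixed lattice $\Z\y$, the sum of $s$ over its bases, taken modulo
translations, is an integer multiple of an orbit sum. It is therefore
zero, and all the chains $\beta_{\Z\y}$ cancel. What remains is pulled
back from $S^\times$. Hence the restriction of $\widetilde u_s$ to
$S^\times$ is represented by
\begin{equation}\label{eq:final}
 \sum_{\x\text{ good}}\bigl(z_\x^\times,\Psi_\x^*(z_\x)\bigr)+
 \sum_{\dim E_\y=1}s(\y)\,
 \bigl(S_{\Xi_\y}^\times,\ \kappa(\y)/\kappa_{\Z\y}\bigr).
\end{equation}

By \eqref{eq:L2}, the $(1-p)$-th power of a local generator of $\det\cK$ is
a local unit $\varrho$ of degree $2$ on $S^\times$. It is well defined
modulo $\ell^t$-th powers. We define a functional on the homology of the
Gersten complex of $S^\times$ modulo $\ell^t$: multiply by $\{\varrho\}$,
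take the residue along the zero section, push forward to $\F$, and apply
$\frac12\log\Nm$. On the pullback of $u_s|_S$, it gives
$\log\Reg_S(u_s)$.

On a pair $(z^\times,\sigma)$, with $z$ superspecial and
$\sigma\in\cL_z^k$, the functional gives
$\frac12\log\Nm(\sigma^2/\varrho^k)$. This equals $\log\Vert\sigma\Vert$,
because $\Vert\varrho\Vert_z=1$. For a constant $a\in\F_p^\times$, the
value is $2\log a$. Applying the functional to \eqref{eq:final} proves the
proposition.
\end{proof}

\section{Proof of Theorems~\ref{thm:explicit} and~\ref{thm:main}}
\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Let $\x$ be a good tuple that occurs in $s$. At $p$, the special
endomorphisms of $z_\x$ form the lattice $\Lambda_{S,p}+\Z_p\x$, and
$\Z_p\x$ is an orthogonal summand of it. The other summand is the lattice
of $z_\x$ as a point of $Y_\x$. Comparing \eqref{eq:hx} with the
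definition of $F_\x$, we see that $h_\x$ is the form $h_{z_\x}$ attached to
$F_\x$.

Theorem~\ref{thm:borcherds} and Proposition~\ref{prop:geometric} now give
\[
 \log\Reg_S(u_s)=-\Sh(h_S)+2\cE_S+b\,\CT(h_S)
 +\sum_{\x\text{ good}}b'_\x .
\]
The third term vanishes by Proposition~\ref{prop:analytic}. The constant
$b'_\x$ depends only on the piece $Y_\x$, and hence only on the type of
$\x$. Goodness also depends only on the type. So the last term disappears
when we sum over a cuspidal cycle $C$. Comparing with
Proposition~\ref{prop:analytic}, we obtain
\[
 \langle\xi_C,s\rangle=(-1)^rn_0\log\Reg_C(u_s).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By Theorem~\ref{thm:dual}, there are syzygies $s_1,\dots,s_k$ that give a
basis of the $\Q(\zeta_N)$-dual of $\cH^{\Gamma_N}\otimes\Q$. Scale them so
that Theorem~\ref{thm:explicit} applies. Since $\cH$ is a finitely
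generated $A$-module, there are $\xi_1,\dots,\xi_k\in\cH$ and $m_1\geq1$
such that
\[
 m_1\Tr\xi=\sum_i\langle\xi,s_i\rangle\,\xi_i
 \qquad\text{for all }\xi\in\cH .
\]
Let $m_2\geq1$ kill the torsion in $H^2(X^*,\omega^r)$. Then $m_2$ kills
the cokernel of $\cH\otimes_AR\to\cH_R$, for all $p$ and $\ell$. So $m_2$
times the displayed identity holds for every $\xi\in\cH_R$.

Take $\xi=\xi_C$, which satisfies $\Tr\xi_C=n_0\xi_C$. For $p$ outside a
finite set $\Sigma$, Theorem~\ref{thm:explicit} gives
\[
 m_1m_2n_0\,\xi_C=(-1)^rm_2n_0\sum_i\log\Reg_C(u_{s_i})\,\xi_i .
\]
Put $m_3:=\prod_{p\in\Sigma}(p-1)$. After multiplication by $m_3$, the
identity also holds for $p\in\Sigma$, since both sides then vanish. Let
$\xi_{i,\mu}$ be the pullback to $X$ of the $\mu$-component of $\xi_i$. The
theorem holds with
\[
 m:=m_1m_2m_3n_0,\qquad
 u:=(-1)^rm_2m_3n_0\sum_i\xi_{i,\mu}\otimes u_{s_i}.\qedhere
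\]
\end{proof}

\end{document}
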